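\documentclass[leqno,12pt]{amsart}

\usepackage{amsthm,amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{Thm}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Quadratic curvature decay]{Minimal hypersurfaces with quadratic curvature decay and infinite topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 3$, we construct a connected, properly embedded minimal hypersurface in $\R^{n+1}$ that has quadratic curvature decay, infinite topological type and faster than Euclidean volume growth. Thus the finiteness theorem of Meeks, P\'erez and Ros for surfaces in $\R^3$ does not extend to any higher dimension, even if conical ends are allowed.
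\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma^n$ be a complete connected minimal hypersurface in $\R^{n+1}$, with second fundamental form $A$. One says that $\Sigma$ has \emph{quadratic curvature decay} when the scale invariant function $|x|^2|A|^2$ is bounded on $\Sigma$.

Hyperplanes and catenoids have this property, and so do the smooth hypersurfaces that Hardt and Simon \cite{HarSim} found on each side of a regular minimising cone. These examples have finite topological type and are conical at infinity. The same is true of any proper $\Sigma$ with quadratic curvature decay and Euclidean volume growth. Indeed, the monotonicity formula makes $|x^\perp|^2|x|^{-n-2}$ integrable at infinity, the curvature bound then gives $|x^\perp|=o(|x|)$, and so $|x|$ has no critical points outside a compact set.

In two situations no hypothesis on the volume is needed. Bessa, Jorge and Montenegro \cite{BesJorMon} proved that $\Sigma$ is proper and of finite topological type if $\limsup d_\Sigma(x_0,x)|A|(x)<1$ at infinity, where $d_\Sigma$ is the intrinsic distance. For embedded surfaces in $\R^3$, Meeks, P\'erez and Ros \cite{MeePerRos} obtained finiteness whatever the decay constant is. This leaves the following problem for $n\geq3$: must an embedded minimal hypersurface with quadratic curvature decay have finite topological type, Euclidean volume growth, or a cone at infinity? We show that it need not have any of them.

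\begin{Thm}
Let $n\geq 3$. There are a connected, properly embedded minimal hypersurface $\Sigma\subset\R^{n+1}$, contained in a half-space, a point $x_0\in\Sigma$ and a constant $C_0$ such that
\begin{equation}\label{decay}
\big(|x|+d_\Sigma(x_0,x)\big)\,|A|(x)\leq C_0\quad\text{for all } x\in\Sigma,
\end{equation}
and
\begin{itemize}
\item[$i)$] $\Sigma$ has infinitely many ends, and its Betti numbers $b_1$ and $b_{n-1}$ are infinite;
\item[$ii)$] $C_0^{-1}\rho^n\log\rho\leq\vol(\Sigma\cap B_\rho(0))\leq C_0\rho^n\log\rho$ for all large $\rho$;
\item[$iii)$] no sequence $\rho_k^{-1}\Sigma$ with $\rho_k\to\infty$ converges to a cone.
\end{itemize}
There is also a connected minimal hypersurface $\Sigma^*$, properly embedded in $\{x_{n+1}>0\}$ and with $|x||A|$ bounded, that is invariant under a non-trivial dilation but is not a cone. Together with $\{x_{n+1}=0\}\setminus\{0\}$, it forms a minimal lamination of $\R^{n+1}\setminus\{0\}$.
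\end{Thm}

In $iii)$, convergence is local Hausdorff convergence and cones have their vertex at the origin. For comparison, here is what happens when $n=2$.

\begin{Thm}[Meeks--P\'erez--Ros \cite{MeePerRos}]
\mbox{}
\begin{itemize}
\item[$i)$] A complete embedded minimal surface in $\R^3$ has quadratic curvature decay if and only if it has finite total curvature.
\item[$ii)$] A minimal lamination of a punctured ball around $0\in\R^3$ on which $|x||A|$ is bounded extends across the origin.
\end{itemize}
\end{Thm}

Non-flat minimal cones rule out a word for word extension of this result, as is pointed out in \cite{MeePerRos} for item $ii)$. Our theorem shows that cones are not the only obstruction. We do not know whether an embedded minimal hypersurface with quadratic curvature decay can grow faster than $\rho^n\log\rho$.

\section{The catenoid and stacks of hyperplanes}

From now on $n\geq3$, and points of $\R^{n+1}$ are written $x=(y,z)\in\R^n\times\R$. The catenoid $\K$ is parametrised by $X(t,\theta)=(\varphi(t)\theta,\psi(t))$ on $\R\times S^{n-1}$, where
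\[
\varphi(t)=\cosh((n-1)t)^{1/(n-1)},\qquad \psi(t)=\int_0^t\varphi^{2-n}.
\]
Its metric, unit normal and second fundamental form satisfy (see \cite{KaaPac})
\[
g_\K=\varphi^2(dt^2+g_{S^{n-1}}),\quad N=(-\varphi^{1-n}\theta,\varphi'/\varphi),\quad |A|^2=n(n-1)\varphi^{-2n}.
\]
Since $n\geq 3$, the number $T=\psi(+\infty)$ is finite. The catenoid is the union of the graphs $z=\pm(T-g(|y|))$ over $\{|y|\geq1\}$, where
\begin{equation}\label{tail}
g(r)=\int_r^\infty\frac{ds}{\sqrt{s^{2n-2}-1}}=\frac{r^{2-n}}{n-2}+O(r^{4-3n}).
\end{equation}
For $r\geq 2$ this expansion can be differentiated any number of times.

Fakhi and Pacard \cite{FakPac} used $\K$ to construct minimal hypersurfaces with finitely many planar ends, and embedded examples were obtained by Coutant \cite{Cou}. Kaabachi and Pacard \cite{KaaPac} joined infinitely many parallel hyperplanes by necks in a periodic way. Aryan and McWeeney \cite{AryMcW} built a non-proper embedded example whose ends accumulate at a hyperplane. The idea of locating necks by a balance of forces goes back to Traizet \cite{Tra}, and Morabito and Traizet \cite{MorTra} treated infinite non-periodic configurations in $\R^3$. Other examples with faster than Euclidean growth are the minimal surfaces of Colding, Mart\'in and Minicozzi \cite{ColMarMin} and the singular stationary varifolds, made of catenoidal pieces, of Colding and Minicozzi \cite{ColMin}.

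Condition \eqref{decay} adds a new requirement: the size of each neck must be comparable to its distance from the origin. The following configuration allows this.

Let $I=\{0,1,2,\dots\}$ or $I=\mathbb{Z}$. The parameters are a small $\e>0$ and a sequence $q=(q_i)\in[3,2^n]^I$. Let $a_i\in\R^n$ be $e_1$ for even $i$ and $e_2$ for odd $i$, and define
\[
R_0=1,\quad R_{i+1}=q_iR_i,\quad P_i=\{\pm R_ia_i\},\quad h_i=2T\e\sum_{j\in I,\,j<i}R_j .
\]
We put $P_{-1}=\emptyset$ if $-1\notin I$. For $p\in P_i$, let
\[
r_p(y)=\frac{|y-p|}{R_i},\qquad G_p=\e R_i\,g(r_p/\e).
\]
The graphs of $h_i+G_p$ and $h_{i+1}-G_p$ over $\{r_p\geq\e\}$ form a catenoid $\K_p$ of waist radius $\e R_i$. So the hyperplanes $z=h_i$ and $z=h_{i+1}$ are to be joined by two necks, and the pair of necks turns by a right angle from each level to the next. The $i$-th hyperplane carries necks at the points of $\Pi_i=P_{i-1}\cup P_i$. Because $q_{i-1}\geq3$, the balls $\{r_p<1/2\}$, $p\in\Pi_i$, are disjoint.

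We will see that the leading term of the force on a neck of level $i$ is a multiple of
\[
\mathcal F_i(q)=f(q_i)+f(1/q_{i-1})-2^{1-n},\qquad f(t)=\frac{t^{n-1}}{(1+t^2)^{n/2}},
\]
where the second term is omitted if $i-1\notin I$. The function $f$ is increasing on $(0,1)$ and satisfies $0<f(t)<1/t$. For $n\geq3$ we have
\[
2^{n-1}f(3)=\tfrac16\big(\tfrac{18}5\big)^{n/2}>\tfrac{11}{10},\quad 2^{n-1}f(\tfrac13)=\tfrac32\big(\tfrac25\big)^{n/2}<\tfrac25,\quad 2^{n-1}f(2^n)<\tfrac12.
\]
Hence, whatever the other entries of $q$ are,
\begin{equation}\label{signs}
\mathcal F_i(q)>\frac{2^{1-n}}{10}\ \text{ if } q_i=3,\qquad \mathcal F_i(q)<-\frac{2^{1-n}}{10}\ \text{ if } q_i=2^n.
\end{equation}

\section{Proof of the Theorem}

We first solve the minimal surface equation up to one real unknown at each level, and then use \eqref{signs} to make all these unknowns vanish. Solving modulo a substitute kernel and measuring the error by a flux integral is a standard scheme; see Breiner and Kapouleas \cite{BreKap}. What makes it work for infinitely many levels here is that every estimate is invariant under dilations.

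Throughout, $c$ and $C$ are positive constants independent of $\e$, $q$ and the level, and $\e$ is small depending only on $n$.

For $p\in\bigcup_iP_i$ and $k=1,2,3,4$, define
\[
\chi_{k,p}=\chi\Big(\frac{6\log r_p}{\log\e}-k\Big),
\]
where $\chi:\R\to[0,1]$ is smooth, $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Then $\chi_{k,p}=1$ where $r_p\leq\e^{(k+1)/6}$, $\chi_{k,p}=0$ where $r_p\geq\e^{k/6}$, and
\begin{equation}\label{cutoff}
|\nabla^l\chi_{k,p}|\leq C_l\,|\log\e|^{-1}|y-p|^{-l}\quad\text{for } l\geq1.
\end{equation}
Let $S_i$ be the graph, over $\{y: r_p\geq\e\text{ for all }p\in\Pi_i\}$, of
\[
u_i=h_i+\sum_{p\in\Pi_i}\pm\Big(1-\sum_{p'\in\Pi_i\setminus\{p\}}\chi_{1,p'}\Big)G_p,
\]
with the plus sign for $p\in P_i$ and the minus sign for $p\in P_{i-1}$. For $p\in P_i$, we regard $r_p$ and $\chi_{k,p}$ as functions on $S_i\cup S_{i+1}$, and extend $\chi_{k,p}$ by zero to the other sheets. Where $r_p\leq\e^{1/3}$, the set $S_i\cup S_{i+1}$ coincides with $\K_p$. Therefore the sheets fit together into a smooth connected hypersurface $S=\bigcup_{i\in I}S_i$.

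We choose the unit normal $N$ of $S$ that points upwards on odd sheets and downwards on even ones. Both $S$ and $N$ are preserved by the group $\Gamma$ generated by the reflections $y_k\mapsto-y_k$, $1\leq k\leq n$.

On $S_i$, put $\sigma=\dist(y,\Pi_i)$ and $R=R_i$ (on a waist, take the larger value of $R$). Then $\sigma\geq c\e R$, and $\sigma=|y-p|$ where $r_p\leq1/2$. By \eqref{tail} and \eqref{cutoff},
\begin{equation}\label{graph}
|\nabla^l(u_i-h_i)|\leq C_l(\e R_i)^{n-1}\sigma^{2-n-l}\quad\text{where all } r_p\geq2\e .
\end{equation}
It follows that there is $c_0>0$ with the following property. For every $x\in S$, the geodesic ball $D_x$ of centre $x$ and radius $c_0\sigma(x)$, dilated by $1/\sigma(x)$, is a graph over its tangent plane with uniformly bounded derivatives of each order.

Fix $\alpha\in(0,1)$ and define
\begin{align*}
\|v\|_2&=\sup_x\,R(x)^{-3/2}\sigma(x)^{1/2}\,\|v\|_{C^{2,\alpha}(D_x)},\\
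\|F\|_0&=\sup_x\,R(x)^{-3/2}\sigma(x)^{5/2}\,\|F\|_{C^{0,\alpha}(D_x)},
\end{align*}
where the H\"older norms are computed after dividing the metric by $\sigma(x)^2$. These norms do not change under dilations if $v$ scales as a length and $F$ as a curvature. So, when working at level $i$, we may assume that $R_i=1$. On $\K$ we use the same norms, with $\sigma=|y|$ and $R=1$.

Let $L=\Delta+|A|^2$ denote the Jacobi operator. Fix a smooth function $\zeta\geq0$ on $\R$ with $\zeta(1)>0$ and $\zeta=0$ on $[2,\infty)$. The first lemma is a version of the linear theory in \cite{FakPac,KaaPac}, with a different weight.

\begin{lemma}\label{catenoid}
For every $F$ on $\K$ with $\|F\|_0<\infty$, there is a unique pair $(v,\lambda)$, with $\|v\|_2<\infty$ and $\lambda\in\R^n\times\{0\}$, such that
\[
Lv=F+\zeta(|y|)\langle N,\lambda\rangle,\qquad\int_\K\zeta(|y|)\,vN_k=0\quad(1\leq k\leq n).
\]
Moreover, $\|v\|_2+|\lambda|\leq C\|F\|_0$.
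\end{lemma}

\begin{proof}
We have $\Delta=\varphi^{-n}\partial_t(\varphi^{n-2}\partial_t)+\varphi^{-2}\Delta_{S^{n-1}}$. With $\tau=\varphi'/\varphi=\tanh((n-1)t)$, this gives
\[
\Delta\varphi^{-1/2}=-\tfrac12\varphi^{-5/2}\big((n-\tfrac52)\tau^2+(n-1)(1-\tau^2)\big)\leq-\tfrac14\varphi^{-5/2}.
\]
Using this barrier on an exhaustion of $\K$, together with the maximum principle and the Schauder estimates, we see that $\Delta$ is an isomorphism between the spaces defined by $\|\cdot\|_2$ and $\|\cdot\|_0$. Multiplication by $|A|^2$ is a compact operator between these spaces, because $\sigma^2|A|^2\to0$ at infinity. Hence the system in the statement is Fredholm of index zero, and it suffices to show that $F=0$ implies $(v,\lambda)=0$.

Suppose $F=0$. Multiply the equation by the Jacobi function $\langle N,\lambda\rangle$, which is $O(\sigma^{1-n})$, and integrate by parts. The boundary terms at infinity vanish, so $\int\zeta\langle N,\lambda\rangle^2=0$ and $\lambda=0$. Thus $Lv=0$.

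Let $b(t)$ be the coefficient in $v$ of a spherical harmonic of degree $l$. Then $|b|+|b'|\leq C\varphi^{-1/2}$ and
\[
(\varphi^{n-2}b')'=\varphi^{n-2}\big(l(l+n-2)-\varphi^2|A|^2\big)b.
\]
For $l=0$, the solutions are spanned by $\tau$ and $\langle X,N\rangle=\psi\tau-\varphi^{2-n}$. Their limits as $t\to\pm\infty$ are $\pm1$ and $T$, so $b=0$. For $l=1$, translations and rotations give the solutions $b_*=\varphi^{1-n}$ and $\varphi'+\psi\varphi^{1-n}$. The second is unbounded, so $b$ is a multiple of $b_*$.

For $l\geq2$, the function $W=\varphi^{n-2}(b'b_*-bb_*')$ tends to zero at $\pm\infty$ and satisfies
\[
W'=\big(l(l+n-2)-(n-1)\big)\varphi^{n-2}bb_*.
\]
On a maximal interval where $b>0$, it would increase strictly from a non-negative value to a non-positive one, which is impossible. The same applies to $-b$, so $b=0$.

Thus $v$ is a combination of $N_1,\dots,N_n$, and the integral conditions give $v=0$.
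\end{proof}

For a small function $v$ on $S$, let $H(v)$ be the mean curvature of the immersion $x\mapsto x+v(x)N(x)$, with the convention $\Delta x=HN$. Define
\[
Z_i=\sum_{p\in P_i}\zeta(r_p/\e)\,\langle N,p/|p|\rangle\quad\text{on }S_i\cup S_{i+1},
\]
and $Z_i=0$ elsewhere. This function is $\Gamma$-invariant and is supported on the two necks of level $i$.

\begin{proposition}\label{solution}
For small $\e$ and every $q\in[3,2^n]^I$, there are a $\Gamma$-invariant function $v$ on $S$ and real numbers $\lambda_i(q)$ such that
\[
H(v)=\sum_{i\in I}\lambda_i(q)Z_i,\qquad\|v\|_2\leq C\e^{n-1+1/12}.
\]
Each $\lambda_i$ is continuous in $q$ for the product topology.
\end{proposition}

\begin{proof}
\emph{The initial error.} We claim that
\begin{equation}\label{error}
\|H(0)\|_0\leq C\e^{n-1+1/12}.
\end{equation}
Work on $S_i$, with $R_i=1$. The mean curvature vanishes where some $r_p\leq\e^{1/3}$, so we may assume $\sigma\geq c\e^{1/3}$. Up to sign, the mean curvature of a graph is $\Delta_0u+\mathcal C(u)$. Here $\Delta_0$ is the Laplacian of $\R^n$, and $\mathcal C(u)=\sum b^{jk}(\nabla u)u_{jk}$ with smooth coefficients $b^{jk}(\xi)=O(|\xi|^2)$. Since $\Delta_0G_p=-\mathcal C(G_p)$, the function $H(0)$ is a signed sum of the terms
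\[
\mathcal C(u_i),\qquad\mathcal C(G_p),\qquad\Delta_0(\chi_{1,p'}G_p)\quad(p\neq p').
\]
By \eqref{tail} and \eqref{graph}, terms of the first two kinds are $O(\e^{3n-3}\sigma^{2-3n})$. After multiplication by $\sigma^{5/2}$ they are $O(\e^{2n-3/2})$. Terms of the third kind are $O(\e^{n-1}\sigma^{-2})$ and are supported where $\sigma\leq\e^{1/6}$. After multiplication by $\sigma^{5/2}$ they are $O(\e^{n-1+1/12})$. The rescaled derivatives obey the same bounds, which proves \eqref{error}.

\emph{An approximate inverse.} Let $F$ be $\Gamma$-invariant, with $\|F\|_0<\infty$. For $p\in P_i$, view $\chi_{3,p}F$ as a function on $\K_p$. Lemma \ref{catenoid}, after a dilation, provides $v_p$ on $\K_p$ with
\[
Lv_p=\chi_{3,p}F+\mu_i(F)\,\zeta(r_p/\e)\langle N,p/|p|\rangle,\qquad\|v_p\|_2\leq C\|F\|_0,
\]
where the norm of $v_p$ is taken with $R=R_i$. We used here that, by uniqueness and $\Gamma$-invariance, the vector given by the lemma is parallel to $p$ and the number $\mu_i(F)$ is the same for $p$ and $-p$.

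Next, view the restriction to $S_i$ of $(1-\sum_{p\in\Pi_i}\chi_{3,p})F$ as a function $F_i$ on $\R^n$ that vanishes near $\Pi_i$. Let $w_i$ be its Newtonian potential, so that $\Delta_0w_i=F_i$. With $R_i=1$, we have
\[
|F_i|\leq C\|F\|_0\sum_{p\in\Pi_i}|y-p|^{-5/2}.
\]
Since $2<5/2<n$, the Newtonian potential of $|y|^{-5/2}$ is a constant multiple of $|y|^{-1/2}$. Hence $|w_i|\leq C\|F\|_0\sigma^{-1/2}$. The Schauder estimates on balls of radius $\sigma/2$ give the corresponding $C^{2,\alpha}$ bounds.

Define
\[
\mathcal PF=\sum_p\chi_{2,p}v_p+\sum_{i\in I}\omega_iw_i,\qquad\omega_i=1-\sum_{p\in\Pi_i}\chi_{4,p},
\]
where $\omega_iw_i$ is regarded as a function on $S_i$ and extended by zero. At most two summands are non-zero at any point, so $\|\mathcal PF\|_2\leq C\|F\|_0$. Since $\chi_{2,p}\chi_{3,p}=\chi_{3,p}$ and $\omega_iF_i=F_i$,
\[
L\mathcal PF=F+\sum_i\mu_i(F)Z_i+\mathcal EF,
\]
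where
\[
\mathcal EF=\sum_p[L,\chi_{2,p}]v_p+\sum_i[\Delta_0,\omega_i]w_i+\sum_i(L-\Delta_0)(\omega_iw_i).
\]
By \eqref{cutoff}, the first two sums have norm at most $C|\log\e|^{-1}\|F\|_0$. On the support of $\omega_i$ we have $\sigma\geq c\e^{5/6}R_i$, so \eqref{graph} gives $\sigma^{l-1}|\nabla^lu_i|\leq C_l\e^{1/3}$ for $l\geq1$. The third sum therefore has norm at most $C\e^{1/3}\|F\|_0$. Altogether,
\begin{equation}\label{remainder}
\|\mathcal EF\|_0\leq C|\log\e|^{-1}\|F\|_0.
\end{equation}

\emph{The non-linear equation.} Write $H(v)=H(0)+Lv+Q(v)$. When $D_x$ is dilated by $1/\sigma(x)$, the function $v$ becomes $v/\sigma(x)$. Its $C^{2,\alpha}$ norm is at most $(R/\sigma)^{3/2}\|v\|_2\leq C\e^{-3/2}\|v\|_2$. The dilated balls have uniformly bounded geometry, so Taylor's formula gives
\begin{equation}\label{quadratic}
\|Q(v)-Q(v')\|_0\leq C\e^{-3/2}\big(\|v\|_2+\|v'\|_2\big)\|v-v'\|_2
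\end{equation}
whenever $\|v\|_2,\|v'\|_2\leq c\e^{3/2}$. Consider the equation
\begin{equation}\label{fixed}
F=-H(0)-\mathcal EF-Q(\mathcal PF)
\end{equation}
on the ball of $\Gamma$-invariant functions with $\|F\|_0\leq\e^{n-1}$. By \eqref{remainder} and \eqref{quadratic}, the right hand side has Lipschitz constant at most $C|\log\e|^{-1}+C\e^{n-5/2}\leq1/2$. By \eqref{error}, it maps the ball into itself. Hence \eqref{fixed} has a unique solution in the ball, and $\|F\|_0\leq2\|H(0)\|_0$. The function $v=\mathcal PF$ and the numbers $\lambda_i(q)=\mu_i(F)$ satisfy the required equation and estimate.

\emph{Continuity.} Fix $\e$, let $q^k\to q$ entry by entry, and let $F^k$ be the corresponding solutions of \eqref{fixed}. The hypersurfaces $S(q^k)$ converge smoothly to $S(q)$ on compact pieces. By the Arzel\`a--Ascoli theorem, a subsequence of $F^k$ converges locally uniformly to a $\Gamma$-invariant function $F^\infty$ on $S(q)$, with $\|F^\infty\|_0\leq C\e^{n-1+1/12}<\e^{n-1}$.

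Along this subsequence, the functions $v_p$ and the numbers $\mu_i$ converge to those of $F^\infty$, by the bound and the uniqueness in Lemma \ref{catenoid}. So do the potentials $w_i$, by dominated convergence. The H\"older bounds make the convergence $C^2$ on compact sets. Only finitely many of these functions enter \eqref{fixed} at a given point, so $F^\infty$ solves \eqref{fixed}. By uniqueness, it is the solution associated with $q$. As this argument applies to every subsequence, $\lambda_i(q^k)\to\lambda_i(q)$.
\end{proof}

Let $\Sigma(q)$ be the normal graph of $v$ over $S$, and let $\Sigma_i$ be its part over $S_i$. Since $\sigma\geq c\e R$ and $n\geq3$,
\begin{equation}\label{small}
|v|\leq C\e^{3/2}R,\qquad\sigma^{-1}|v|+|\nabla v|+\sigma|\nabla^2v|\leq C\e^{1/2}.
\end{equation}
We now find the sign of $\lambda_i$ on two opposite faces of the cube of parameters.

\begin{lemma}\label{force}
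For small $\e$, we have $\lambda_i(q)>0$ if $q_i=3$ and $\lambda_i(q)<0$ if $q_i=2^n$.
\end{lemma}

\begin{proof}
Assume $R_i=1$, and write $a=a_i\in P_i$. Let $B\subset\R^n$ be the ball of centre $a$ and radius $1/4$, with outward normal $\nu$. Let $\Omega$ be the part of $\Sigma_i\cup\Sigma_{i+1}$ over $B$, with outward conormal $\eta$. The divergence theorem gives
\begin{equation}\label{flux}
\lambda_i\int_\Omega\zeta(r_a/\e)\langle N,a\rangle\langle N_{\Sigma},a\rangle=\int_{\partial\Omega}\langle\eta,a\rangle,
\end{equation}
where $N_\Sigma$ is the normal of $\Sigma(q)$. By \eqref{small}, the integral on the left is $\e^n\big(\int_\K\zeta\langle N,a\rangle^2+O(\e^{1/2})\big)$, which is positive.

Near $\partial B$, the sheets $\Sigma_i$ and $\Sigma_{i+1}$ are graphs of functions $\tilde u_i$ and $\tilde u_{i+1}$. By Proposition \ref{solution}, these differ from $u_i$ and $u_{i+1}$ by $O(\e^{n-1+1/12})$ in $C^1$. Put $\Phi_p=|p|^{n-1}|y-p|^{2-n}/(n-2)$. By \eqref{tail}, in $C^1$ near $\partial B$,
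\begin{align*}
\e^{1-n}(\tilde u_i-h_i)&=\Phi_a+\Phi_{-a}-\sum_{p\in P_{i-1}}\Phi_p+O(\e^{1/12}),\\
-\e^{1-n}(\tilde u_{i+1}-h_{i+1})&=\Phi_a+\Phi_{-a}-\sum_{p\in P_{i+1}}\Phi_p+O(\e^{1/12}).
\end{align*}
The graph of a function $u$ contributes to the right hand side of \eqref{flux} the amount
\[
\int_{\partial B}\Big(\sqrt{1+|\nabla u|^2}\,\langle a,\nu\rangle-\frac{\partial_au\,\partial_\nu u}{\sqrt{1+|\nabla u|^2}}\Big)=J(u)+O\big(\sup_{\partial B}|\nabla u|^4\big),
\]
where
\[
J(u)=\int_{\partial B}\Big(\tfrac12|\nabla u|^2\langle a,\nu\rangle-\partial_au\,\partial_\nu u\Big).
\]

Suppose that $u=\Phi_a+w$, with $w$ harmonic near $\overline B$. The field $\frac12|\nabla u|^2a-(\partial_au)\nabla u$ is divergence free away from $a$, so $J(u)$ can be computed on a sphere of radius $s\to0$ around $a$. There $\nabla\Phi_a=-s^{1-n}\nu$. The terms quadratic in $\Phi_a$ integrate to zero by symmetry, and those quadratic in $w$ tend to zero. The mixed terms add up to $s^{1-n}\partial_aw$. Hence
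\[
J(\Phi_a+w)=|S^{n-1}|\,\partial_aw(a).
\]
Now $\partial_a\Phi_{-a}(a)=-2^{1-n}$, while $\partial_a\Phi_p(a)=-f(|p|)$ for $p$ orthogonal to $a$. The two points of $P_{i+1}$ have norm $q_i$, those of $P_{i-1}$ have norm $1/q_{i-1}$, and all of them are orthogonal to $a$. Adding the contributions of the two sheets, we obtain
\[
\int_{\partial\Omega}\langle\eta,a\rangle=2|S^{n-1}|\,\e^{2n-2}\big(\mathcal F_i(q)+O(\e^{1/12})\big),
\]
uniformly in $i$ and $q$. The lemma follows from \eqref{signs} and \eqref{flux}.
\end{proof}

\begin{corollary}\label{minimal}
Let $\e$ be small.
\begin{itemize}
\item[$i)$] If $I=\{0,1,2,\dots\}$, then $\Sigma(q)$ is minimal for some $q$.
\item[$ii)$] If $I=\mathbb Z$, then for some constant sequence $q_i=q_*$ the hypersurface $\Sigma(q)$ is minimal and invariant under $x\mapsto q_*^2x$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\pi:\R\to[3,2^n]$ be the nearest point projection. The map $q\mapsto\big(\pi(q_i+\lambda_i(q))\big)_{i\in I}$ is a continuous self-map of the compact convex subset $[3,2^n]^I$ of the locally convex space $\R^I$. By the Schauder--Tychonoff theorem, it has a fixed point. By Lemma \ref{force}, no entry of the fixed point is $3$ or $2^n$. Hence every $\lambda_i$ vanishes there, which proves $i)$.

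For $ii)$, let $q_i=q_*$ for all $i$, and let $O$ be the reflection of $\R^n$ that exchanges $e_1$ and $e_2$. Since $h_i=2T\e q_*^i/(q_*-1)$, the similarity $\Lambda(y,z)=q_*(Oy,z)$ maps $S_i$ onto $S_{i+1}$. It reverses $N$. The transformation $F\mapsto-q_*^{-1}F\circ\Lambda^{-1}$ preserves $\|\cdot\|_0$ and $\Gamma$-invariance, and commutes with the right hand side of \eqref{fixed}. By uniqueness it fixes the solution, so $\Sigma(q)$ is invariant under $\Lambda$ and under $\Lambda^2=q_*^2\,\mathrm{Id}$. In particular, all the $\lambda_i$ vanish as soon as $\lambda_0$ does. By Lemma \ref{force} and continuity, this happens for some $q_*\in(3,2^n)$.
\end{proof}

These minimal hypersurfaces are smooth, by elliptic regularity. The following proposition completes the proof of the Theorem.

\begin{proposition}
Fix a sufficiently small $\e$. The hypersurfaces in items $i)$ and $ii)$ of Corollary \ref{minimal} have the properties stated in the Theorem for $\Sigma$ and $\Sigma^*$, respectively.
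\end{proposition}

\begin{proof}
\emph{Embeddedness.} Choose $M\geq2$, depending only on $n$, with $4g(M)\leq2^{-n-1}T$. Cut $S$ along the spheres $r_p=M\e$. The pieces are the \emph{cores} $\{r_p\leq M\e\}\subset\K_p$ and one \emph{outer part} of each sheet.

On the outer part of $S_i$ we have $|u_i-h_i|\leq2^{-n-1}T\e R_i$, whereas $h_{i+1}-h_i=2T\e R_i$. A core of level $i$ lies between the heights $h_i$ and $h_{i+1}$. Cores of equal or consecutive levels lie over well separated balls. Thus two pieces without a common boundary sphere are at distance at least $c\e R$, where $R$ is the larger of their scales. By \eqref{small}, their images in $\Sigma(q)$ are disjoint. For the same reason, the image of the core at $p$ misses the images of the points with $r_p\geq2M\e$ on the two adjacent sheets.

The set $\{r_p\leq2M\e\}\subset\K_p$ is similar to a fixed compact piece of $\K$, which by \eqref{small} is perturbed by $O(\e^{1/2})$ in $C^1$. So it stays embedded. An outer part is a graph of bounded slope over the complement of at most four well separated balls, and the derivative of $vN$ is $O(\e^{1/2})$. So its horizontal projection stays injective after the perturbation. Hence $\Sigma(q)$ has no self-intersections.

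The same description shows that
\begin{equation}\label{height}
c\e R_i\leq z\leq C\e R_i\quad\text{on }\Sigma_i,\text{ whenever }i-1\in I,
\end{equation}
and that $|z|\leq C\e$ on $\Sigma_0$. Each sheet is proper. Therefore $\Sigma$ is properly embedded in $\R^{n+1}$ and lies in a half-space, and $\Sigma^*$ is properly embedded in $\{z>0\}$.

\emph{Curvature decay.} By \eqref{small} and the bounded geometry of the balls $D_x$, we have $|A|\leq C/\sigma$ on both hypersurfaces. On $\Sigma_i$,
\[
|x|\leq\sigma+CR_i\leq C\sigma/\e .
\]
A point of $\Sigma_i\subset\Sigma$ can be joined to a fixed point $x_0\in\Sigma_0$ with $|x_0|\leq1$ by a path that crosses one neck of each level $j<i$ and has length at most $C(\sigma+\sum_{j\leq i}R_j)\leq C\sigma/\e$. This proves \eqref{decay}, and also the bound on $|x||A|$ for $\Sigma^*$.

\emph{Topology.} The sheet $\Sigma_i$ has compact boundary and contains an end asymptotic to $\{z=h_i\}$, so there are infinitely many ends. For each $i$, choose one waist sphere of level $i$, and a loop in $\Sigma_i\cup\Sigma_{i+1}$ that goes up through one neck of level $i$ and down through the other. The intersection number of the $i$-th loop with the $j$-th sphere is $\pm\delta_{ij}$. Hence $b_1$ and $b_{n-1}$ are infinite.

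\emph{Volume.} For $i\geq0$ we have $3^i\leq R_i\leq2^{ni}$. By \eqref{height}, a sheet of $\Sigma$ that meets $B_\rho(0)$ has $\e R_i\leq C\rho$. For large $\rho$ there are at most $C\log\rho$ such sheets. Each has volume at most $C\rho^n+C(\e R_i)^n\leq C\rho^n$ in the ball. Conversely, at least $c\log\rho$ sheets have $R_i\leq\rho/4$. Each of them contains a graph over $\{\rho/2<|y|<3\rho/4\}$ that lies in $B_\rho(0)$. This proves item $ii)$ of the Theorem.

\emph{Absence of cones.} By \eqref{small} and the proof of embeddedness, in a ball of radius $c\e R_i$ around a point of a waist of level $i$, the hypersurface is a single graph. All its principal curvatures there have absolute value between $c/(\e R_i)$ and $C/(\e R_i)$. On a smooth piece of a cone, on the other hand, the radial direction is in the kernel of the shape operator. So $\Sigma^*$ is not a cone.

Given $\rho_k\to\infty$, choose levels $i_k$ with $R_{i_k}\leq\rho_k<R_{i_k+1}$. After dilation by $1/\rho_k$, elliptic estimates show that the graphs just described converge smoothly along a subsequence. Thus any limit of $\rho_k^{-1}\Sigma$ coincides, near some point other than the origin, with a smooth hypersurface whose shape operator is invertible. It is not a cone.

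Finally, by \eqref{graph} and Proposition \ref{solution}, the sheets $\Sigma_i$ of $\Sigma^*$ converge to $\{z=0\}$ as $i\to-\infty$. On compact sets that avoid the origin they are eventually disjoint minimal graphs, and the convergence is smooth. Hence $\Sigma^*$ and the punctured hyperplane form a minimal lamination of $\R^{n+1}\setminus\{0\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AryMcW} S. Aryan and A. D. McWeeney, \emph{On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions}, arXiv:2602.16048.

\bibitem{BesJorMon} G. P. Bessa, L. Jorge and J. F. Montenegro, \emph{Complete submanifolds of $\R^n$ with finite topology}, Comm. Anal. Geom. \textbf{15} (2007), arXiv:math/0601582.

\bibitem{BreKap} C. Breiner and N. Kapouleas, \emph{Complete constant mean curvature hypersurfaces in Euclidean space of dimension four or higher}, arXiv:1707.04008.

\bibitem{ColMarMin} T. H. Colding, F. Mart\'in and W. P. Minicozzi II, \emph{Minimal surfaces with rapid area growth}, arXiv:2605.28504.

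\bibitem{ColMin} T. H. Colding and W. P. Minicozzi II, \emph{Height of minimal surfaces: sharp thresholds}, arXiv:2610.23629.

\bibitem{Cou} A. Coutant, \emph{Deformation and construction of minimal surfaces}, Ph.D. thesis, Universit\'e Paris-Est, 2012.

\bibitem{FakPac} S. Fakhi and F. Pacard, \emph{Existence result for minimal hypersurfaces with a non-zero finite number of planar ends}, Manuscripta Math. \textbf{103} (2000), 465--512.

\bibitem{HarSim} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

\bibitem{KaaPac} S. Kaabachi and F. Pacard, \emph{Riemann minimal surfaces in higher dimensions}, J. Inst. Math. Jussieu \textbf{6} (2007), arXiv:math/0603662.

\bibitem{MeePerRos} W. H. Meeks III, J. P\'erez and A. Ros, \emph{Local removable singularity theorems for minimal laminations}, J. Differential Geom. \textbf{103} (2016), arXiv:1308.6439.

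\bibitem{MorTra} F. Morabito and M. Traizet, \emph{Non-periodic Riemann examples with handles}, Adv. Math. \textbf{229} (2012), arXiv:1011.6539.

\bibitem{Tra} M. Traizet, \emph{Adding handles to Riemann's minimal surfaces}, J. Inst. Math. Jussieu \textbf{1} (2002), 145--174.

\end{thebibliography}

\end{document}
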